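\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,tikz-cd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Surjectivity of the local Langlands correspondence over local function fields}
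\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a local field $F$ of characteristic $p>0$. We prove that every elliptic $L$-parameter is the Genestier--Lafforgue parameter of a supercuspidal representation of $G(F)$. Hence every semisimple parameter occurs when $G$ is quasi-split. There is no condition on $p$ or on the ramification. We also prove that the packet of an elliptic parameter has, on each rigid inner form, the cardinality predicted by Kaletha and Dillery, and that on the quasi-split form it carries a unique line of characters that are stable on the elliptic set.
\end{abstract}

\section{Introduction}

\subsection{Motivation}
Let $G^*$ be a quasi-split reductive group over a local function field $F$, let $Z\subset G^*$ be a finite central subgroup, and put $\overline G=G^*/Z$. Extending work of Kaletha, Dillery \cite{Dil1} constructed a gerbe $\mathcal E$ whose cohomology classifies the rigid inner twists of $G^*$. He conjectured \cite[Conjecture 7.14]{Dil1} that a tempered parameter $\varphi$ determines a finite set $\Pi_\varphi$ of representations of these twists and a commutative diagram
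\begin{equation}\label{conj}
\begin{tikzcd}
\Pi_\varphi \arrow[r,"\sim"]\arrow[d] & \mathrm{Irr}(\pi_0(S_\varphi^+))\arrow[d]\\
H^1(\mathcal E,Z\to G^*)\arrow[r] & \pi_0(Z(\widehat{\overline G})^+)^*.
\end{tikzcd}
\end{equation}
Here $S_\varphi$ is the centralizer of $\varphi$ in $\hG$. The groups $S_\varphi^+$ and $Z(\widehat{\overline G})^+$ are the preimages of $S_\varphi$ and $Z(\hG)^\Gamma$ in $\widehat{\overline G}$.

There is a candidate for the packets. Genestier and Lafforgue \cite{GL} attach a semisimple parameter $\varphi_\pi\colon W_F\to{}^LG$ to every irreducible representation $\pi$ of a reductive group $G(F)$. Their map agrees with that of Fargues and Scholze \cite{FS,Li}. Write $\Pi_\varphi(G)$ for its fiber over $\varphi$. A semisimple $\varphi$ is \emph{elliptic} if $\bar S_\varphi=S_\varphi/Z(\hG)^\Gamma$ is finite. In that case $\Pi_\varphi(G)$ consists of supercuspidal representations and should be the packet in \eqref{conj}. The construction does not show that this set is non-empty.

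For $\mathrm{GL}_n$ this is a theorem of Laumon, Rapoport and Stuhler. For general groups, the known results assume that $p$ does not divide the order of the Weyl group. Under that assumption, Cotner and Feng \cite{CF} show for tame $G$ that the fibers are finite and that every elliptic parameter is attained on inertia. Under the same assumption, Beuzart-Plessis, Harris and Thorne \cite{BHT} obtain surjectivity for unramified semisimple groups, conditionally on a stable twisted trace formula. Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} decompose the span of an elliptic packet into stable and endoscopic parts, but do not determine its dimension. We prove the following, with no hypotheses.

\begin{thm}\label{A}
Let $G$ be a connected reductive group over $F$. Every elliptic parameter of $G$ is the parameter of a supercuspidal representation of $G(F)$. If $G$ is quasi-split, then $\pi\mapsto\varphi_\pi$ is surjective onto the set of semisimple parameters.
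\end{thm}

\begin{thm}\label{B}
Let $\varphi$ be an elliptic parameter of $G^*$. Let $G$ be a $Z$-rigid inner twist of $G^*$, and let $\zeta$ be the corresponding character of $\pi_0(Z(\widehat{\overline G})^+)$.
\begin{enumerate}
\item The set $\Pi_\varphi(G)$ is finite. Its cardinality is the number of irreducible representations of $\pi_0(S_\varphi^+)$ on which $\pi_0(Z(\widehat{\overline G})^+)$ acts by $\zeta$. Thus there is a bijection making \eqref{conj} commute.
\item The linear combinations of characters of $\Pi_\varphi(G^*)$ that are stable on the elliptic set form a line. It is spanned by a combination $\Theta_\varphi$ with positive coefficients.
\item Suppose $G$ is semisimple and simply connected. On the elliptic set, the characters of $\Pi_\varphi(G)$ span the same space as the endoscopic transfers of the $\Theta_\psi$, where $(H,s,\eta)$ runs over the elliptic endoscopic data and $\eta\circ\psi=\varphi$.
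\end{enumerate}
\end{thm}

This is not all of the conjecture. We do not normalize the bijection by a Whittaker datum, and we do not identify the coefficients in (3) with a character table. We also do not separate the tempered packets with non-trivial monodromy.

\subsection{Overview}
The proof is an induction on the group and on the image of $\varphi$. Suppose that $G$ is simply connected. If $S_\varphi\neq1$, then $\varphi$ comes from a smaller group by endoscopy. If $S_\varphi=1$, we restrict $\varphi$ to a cyclic extension, find a Galois-fixed member of the packet there, and descend it. The use of solvable base change goes back to Langlands and Tunnell, and was proposed for this problem in \cite{Har,BHT}. The difficulty is to find the fixed member. One exists if the packet over the extension has the expected size, so existence and size must be proved together.

We obtain the size by a count. Let $\theta$ generate the Galois group of a cyclic extension. The number of members of a packet fixed by $\theta$ is the trace of $\theta$ on the span of their characters, and endoscopy bounds this trace from above. The same number bounds the dimension of the space of twisted characters, and base change bounds that dimension from below. The two bounds leave room for at most one stable character for each parameter.

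In \S2 we show that characters can be computed as principal values on the regular set. In \S3 we fix transfer factors. In \S4 we study global parameters with large image and treat the trivial parameter. In \S5 we compare simple trace formulas, in the tradition of Clozel, Labesse, Hales and Arthur \cite{Art96}. At the bad places we transfer only functions with regular support, so we need neither the transfer conjecture nor the full stable trace formula. The induction is in \S6, and the theorems are proved in \S7.

\subsection{Notation and terminology}
We fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\C$. A \emph{parameter} is a $\hG$-conjugacy class of continuous semisimple $L$-homomorphisms of a Weil group. If $L/F$ is a finite Galois extension splitting $G$, then $\Psi_G(L/F)$ is the finite set of parameters that are trivial on $W_L$. We call such parameters \emph{finite}. Every elliptic parameter is an unramified twist of a finite one. We write $\Pi(\Psi)$ for the union of the packets of a set $\Psi$ of parameters.

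The map $\pi\mapsto\varphi_\pi$ is compatible with duality for tori, twisting, central characters and parabolic induction. It is also compatible with homomorphisms inducing an isomorphism of adjoint groups, and with isomorphisms of $(F,G)$ \cite[Theorem I.9.6]{FS}. Over a global function field, a cuspidal automorphic representation with central character of finite order has a parameter \cite{LafV}. Its semisimplified restrictions are the local parameters \cite{GL,Li}. We use one normalization of class field theory for these maps and for transfer factors.

Let $\mathfrak Z(G)$ be the Bernstein center. For a representation $V$ of ${}^LG$ and $\gamma\in W_F$, the function $\pi\mapsto\tr V(\varphi_\pi(\gamma))$ belongs to $\mathfrak Z(G)$. Polynomials in these functions are called \emph{cyclic}. Given finitely many parameters outside $\Psi_G(L/F)$, there is a cyclic element that vanishes on them and equals $1$ on $\Psi_G(L/F)$.

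An element is \emph{regular} if it is strongly regular semisimple. It is \emph{elliptic} if it is regular and its centralizer is anisotropic modulo the center. It is \emph{compact} if it is bounded modulo the center. The function field versions of the Hasse principle, strong approximation and Kottwitz's duality theorems \cite{Tha} are used without comment.

\section{Preliminaries on characters}

Let $F'/F$ be cyclic of degree $n\geq1$ with generator $\theta$, and put $\widetilde G=G(F')\theta$. Whenever $n>1$, we assume that $G$ is a Levi subgroup of a quasi-split semisimple simply connected group. Then $G_\der$ is simply connected, $D=G/G_\der$ is an induced torus, and $H^1(-,G)$ vanishes over local and global function fields. The norm of $\delta\theta$ is the stable class in $G(F)$ of $\delta\theta(\delta)\cdots\theta^{n-1}(\delta)$. We call $\delta\theta$ regular, elliptic or compact if its norm is. For $n>1$, characters and orbital integrals are twisted.

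We fix a lattice $\Xi$ in the split center of $G(F)$, small enough to act trivially on the representations being studied. Test functions are $\Xi$-invariant. When $G(F')$ and $G(F)$ are compared, we use $\Xi^n$ on $G(F)$.

\subsection{Standard facts}
The following hold in any characteristic \cite{LH}. Characters are locally constant on the regular set, and van Dijk's formula for induced characters holds. The trace Paley--Wiener theorem holds, and a function all of whose traces vanish is a sum of commutators.

Call $f$ \emph{cuspidal} if its trace vanishes on all properly induced representations. The non-elliptic regular orbital integrals of such an $f$ vanish. It has non-zero traces at only finitely many infinitesimal characters, which form its \emph{spectrum}. If $f$ has elliptic support and $z$ is in the Bernstein center, then $zf$ is cuspidal.

For $n=1$, a cuspidal function is congruent modulo commutators to one supported on compact elements \cite{CH}. For any $n$, a supercuspidal character vanishes at non-compact elements $g$. This is Deligne's argument: there are arbitrarily small open subgroups $U$ with $(e_Uge_U)^m=e_Ug^me_U$, so these operators are nilpotent.

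\subsection{A principal value formula}
Fix a non-zero invariant regular function on $G_{\mathrm{ad}}$ that vanishes off the regular set. Let $\mathsf d$ be its composite with the norm.

\begin{prop}\label{pv}
Let $\Theta$ be the character of a representation $V$ of finite length, and let $f$ be supported on compact elements of $\widetilde G$. Then $\Theta(f)=\lim_{\epsilon\to0}\int_{|\mathsf d|>\epsilon}\Theta f$.
\end{prop}

\begin{proof}
We may assume that $f$ is supported in the stabilizer of a point $o$ of the reduced building of $G(F')$. Let $U_y^{(e)}$ be the subgroups of \cite{SS}, and choose $e$ so that $V$ is generated by each $V^{U_y^{(e)}}$. For a finite convex subcomplex $\Sigma$, put $V_\Sigma=\sum_{y\in\Sigma}V^{U_y^{(e)}}$. The chain complex of $\Sigma$ with coefficients $V^{U_\sigma^{(e)}}$ resolves $V_\Sigma$ \cite[Theorem 2.4]{MS}.

Put $K_r=U_o^{(r)}$. Given $y$, choose an apartment through $o$ and $y$ and simple roots with $\alpha_i(y-o)\geq0$. Define $y'$ by $\alpha_i(y'-o)=\min(\alpha_i(y-o),r)$. Every root subgroup of $U_{y'}^{(e)}$ lies in $K_r$ or in $U_y^{(e)}$, so $U_{y'}^{(e)}\subset K_rU_y^{(e)}$. Hence $e_{K_r}V^{U_y^{(e)}}\subset e_{K_r}V^{U_{y'}^{(e)}}$. It follows that $V^{K_r}\subset V_{\Sigma_r}$, where $\Sigma_r$ is the convex hull of a ball of radius $O(r)$ around $o$.

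The function $f_\epsilon=f\cdot1_{|\mathsf d|\leq\epsilon}$ is bi-invariant under $K_r$ for some $r=O(|\log\epsilon|)$. Computing its trace on the resolution of $V_{\Sigma_r}$ gives
\[
|\Theta(f_\epsilon)|\leq C\sum_{\sigma\subset\Sigma_r}\vol\{g\in\Omega: g\sigma=\sigma,\ |\mathsf d(g)|\leq\epsilon\}.
\]
Here $\Omega$ is a fixed finite union of cosets of the parahoric subgroup $K$ of $o$, stable under $K$-conjugation. The number of $K$-orbits of facets of $\Sigma_r$ is polynomial in $r$. Represent them in one apartment. Then each stabilizer $K_\sigma$ contains one of finitely many compact open subgroups $B_0$ of minimal parabolic subgroups. In each coset of $K$, the elements fixing $\sigma$ form at most one coset of $K_\sigma$. So an orbit contributes at most
\[
C'\sup_{g\in\Omega}\vol\{b\in B_0:|\mathsf d(gb)|\leq\epsilon\}.
\]
Every coset of a Borel subgroup meets every regular conjugacy class over $\bar F$ \cite{EG}. Hence the analytic function $b\mapsto\mathsf d(gb)$ does not vanish identically near any point. By Weierstrass preparation and the compactness of $\Omega$, the supremum is $O(\epsilon^a)$ for some $a>0$. Thus $\Theta(f_\epsilon)\to0$.
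\end{proof}

\begin{cor}\label{ell}
\begin{enumerate}
\item For $n=1$ and cuspidal $f$, the trace $\Theta(f)$ is the principal value of the Weyl integration formula over the elliptic classes.
\item For $n=1$, a virtual representation whose character vanishes on the elliptic set is a combination of properly induced representations.
\item Let $n=1$ or let $G$ be semisimple. The characters of $\theta$-stable supercuspidal representations are linearly independent on the elliptic set, and their matrix coefficients have non-zero elliptic orbital integrals. For $n=1$, each supercuspidal character is orthogonal to all other irreducible characters for the principal value pairing on the elliptic set.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is immediate from the proposition and \S2.1. Part (2) follows from (1) and the trace Paley--Wiener theorem. For (3), apply the proposition to the restriction of a matrix coefficient to the compact elements. Its elliptic orbital integrals are proportional to the conjugate of the character, by Harish-Chandra's formula.
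\end{proof}

\section{Transfer factors}

\subsection{Standard endoscopy}
Let $n=1$ and let $G_\der$ be simply connected. View $G$ as a rigid inner twist of $G^*$ with character $\zeta$, trivial if $G=G^*$. For an elliptic torus $T$ put $\mathfrak K(T)=\hT^\Gamma/Z(\hG)^\Gamma$. Each element of $\mathfrak K(T)$ determines an elliptic endoscopic datum $(H,s,\eta)$ with $s\in Z(\hH)^\Gamma$. Here $\eta\colon{}^LH\to{}^LG$ exists by \cite{Lan79}, and after an unramified twist it is defined on a finite Galois group. A cyclic $z\in\mathfrak Z(G)$ gives, through $\eta$, an element $z^H\in\mathfrak Z(H)$.

Let $\Delta$ be the transfer factor of \cite[\S7.2]{Dil1}. For $G=G^*$ it is the factor $\Delta_0$ of \cite{LS} attached to a pinning. Put $O^H_{\gamma_H}(f)=\sum_\gamma\Delta(\gamma_H,\gamma)O_\gamma(f)$. We say that $f$ and $f^H$ \emph{match} if $O^H_{\gamma_H}(f)=SO_{\gamma_H}(f^H)$ for all $G$-regular $\gamma_H$. A function with regular support has a match with $G$-regular support. The match can be chosen \emph{stabilizing}, meaning that its orbital integrals are constant on stable classes. The fundamental lemma for the spherical Hecke algebra holds in every characteristic \cite{BI}.

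The finite group $\Out(H)$ of automorphisms of the datum acts on $H$, preserving a pinning. Suppose $\alpha\in\Out(H)$ is represented by $x\in\hG$. Invariance of $\Delta$ under isomorphisms of refined data \cite[\S7.2]{Dil1} gives
\begin{equation}\label{out}
\Delta(\alpha\gamma_H,\gamma)=\zeta([\dot x,\dot s])^{\pm1}\lambda_\alpha(\gamma_H)\Delta(\gamma_H,\gamma).
\end{equation}
The dots denote lifts to $\widehat{\overline G}$, and $\lambda_\alpha$ is the character of $H(F)$ that compares $\eta\circ\alpha$ with $\Ad(x)\circ\eta$. We let $\Out(H)$ act on functions and representations of $H(F)$ with this twist. Its effect on parameters is then conjugation by $x$. So $z^H$ is invariant, and $f^H$ can be chosen invariant.

For a stable function $\Theta$ on the elliptic set of $H(F)$, define $\Tr(\Theta)$ on the elliptic set of $G(F)$ by $\Tr(\Theta)(f)=\Theta(f^H)$. Fourier inversion on the groups $\mathfrak K(T)$ decomposes each smooth class function on the elliptic set into \emph{$H$-components}. These are invariant stable functions on the $G$-regular elliptic sets of the groups $H$. The only component of $\Tr(\Theta)$ is a multiple of $\sum_\alpha\alpha\Theta$. We call the $G^*$-component the \emph{stable projection}. Dually, an invariant $f^H$ with $G$-regular elliptic support matches a function $f$ which is \emph{$H$-pure}: it has elliptic support, and it matches $0$ for all other data.

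\subsection{Base change}
Now let $n>1$. The following follows Kottwitz's treatment of base change \cite{Kot86b}. Identify $\Gal(F'/F)$ with $\{0,\dots,n-1\}$ by means of $\theta$. Let $\varepsilon\in Z^2(\Gamma,\Z)$ be the cocycle of carries for addition modulo $n$. Let $\gamma\in G(F)$ be regular with centralizer $T$. If $\delta\theta(\delta)\cdots\theta^{n-1}(\delta)=g\gamma g^{-1}$, put
\[
a_\sigma=g^{-1}\,\delta\theta(\delta)\cdots\theta^{i-1}(\delta)\,\sigma(g)\qquad(\sigma\mapsto\theta^i,\ 0\leq i<n).
\]
Then $a$ is a $1$-cochain in $T$ with $\partial a=\gamma^\varepsilon$. Since $H^1(F',G)=1$, this gives a bijection from the twisted classes with norm $\gamma$ to such cochains modulo coboundaries. The latter set is a torsor under $H^1(F,T)$ if $\gamma^\varepsilon$ vanishes in $H^2(F,T)$, and is empty otherwise. In particular, an elliptic $\gamma$ is a norm if and only if its image in $D(F)$ is, because $H^2(F,T\cap G_\der)=0$. The same description applies over global fields and to \'etale algebras $F'$.

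For $H=G$, matching means equality of stable twisted and stable orbital integrals, the latter vanishing off the norms. We use other data only when $G$ is semisimple. Let $(H,s,\eta)$ be elliptic, with $s$ of order $m$. Let $H_1$ be the central extension of $H$ by $\mathbb G_m$ that is dual to $(\hH\times\C^\times)/\langle(s,e^{2\pi i/m})\rangle$. Given $\gamma_1\in H_1(F)$ above $\gamma_H$, lift $a$ to a cochain $a_1$ in the centralizer $T_1$ of $\gamma_1$. Then $\partial a_1\cdot\gamma_1^{-\varepsilon}$ is a $2$-cocycle in $\mathbb G_m$. Put
\[
\Delta(\gamma_1,\delta)=\Delta_0(\gamma_H,\gamma)\exp\bigl(\pm2\pi i\,\mathrm{inv}(\partial a_1\cdot\gamma_1^{-\varepsilon})\bigr).
\]
Translating $a$ by an element of $H^1(F,T)$ multiplies the exponential by the pairing of that element with $s^{\pm1}$. We choose the sign so that $\Delta$ does not depend on the choice of $\gamma$ in its stable class. Under $\mathbb G_m(F)$ the factor transforms by a character cutting out $F'$. The parameters of $H_1$ with the corresponding central character map $W_{F'}$ into ${}^LH$.

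\begin{lem}\label{unit}
If $F'$, $G$, $H$ and $\eta$ are unramified, then the units of the spherical Hecke algebras match.
\end{lem}

\begin{proof}
Let $\sigma$ be the Frobenius of the completed maximal unramified extension $\breve F$. By Steinberg's theorem we may take $g\in G(\breve F)$. The twisted orbital integral of the unit is the volume modulo $T(F)$ of the set of points of $G(\breve F)/G(\breve{\mathcal O})$ fixed by $\gamma$ and by $a_\sigma\sigma$. Both sides vanish unless $\gamma$ is bounded. In that case $a_\sigma$ has torsion class in $B(T)$, so it defines $a^\flat\in H^1(F,T)$. The volume is then the orbital integral of the unit at the twist of $\gamma$ by $a^\flat$. The map $a\mapsto a^\flat$ is a bijection of torsors, functorial in $(T,\gamma)$. Functoriality for $T_1\to T$ shows that, for bounded $\gamma_1$, the exponential in $\Delta$ is the pairing of $a^\flat$ with $s^{\pm1}$. The lemma now follows from the standard fundamental lemma.
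\end{proof}

\section{Global parameters with large image}

In this section $K$ is a global function field.

\subsection{Rigidity}\label{rig}
Let $\hG$ be adjoint, with Weyl group $W$. Let $(H,s,\eta)$ be an endoscopic datum with $s$ of finite order, defined on a finite Galois group $\Lambda$. We allow $H=G$. Fix a maximal torus $\hT\subset\hH$.

A connected reductive subgroup of $\hH_{\mathrm{ad}}$ containing a regular unipotent element has trivial centralizer. So there are finitely many such subgroups up to conjugacy, each has finite index in its normalizer, and the proper ones have smaller rank. Call $t\in\hT$ \emph{generic} if it satisfies three conditions. Its order is a prime different from $p$ and larger than $|W|$ and all these indices. The roots of $\hG$ take distinct values different from $1$ at $t$. Finally, no $W$-translate of $t$ maps into a conjugate of one of the proper subgroups. Generic elements exist, since we have excluded only finitely many proper closed subgroups of $\hT$.

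\begin{lem}\label{twin}
Let $\sigma\colon W_K\to\eta({}^LH)$ be semisimple. Suppose that:
\begin{enumerate}
\item[(i)] at some place, its semisimplified restriction is finite;
\item[(ii)] at some place, the Frobenius eigenvalues on $\hg$ have the same absolute values as for the parameter of the Steinberg representation of $H$;
\item[(iii)] its image contains an element whose semisimple part is conjugate to a generic $t$.
\end{enumerate}
Then the Zariski closure $R$ of its image contains $\hH_\der$. If $\sigma'\colon W_K\to{}^LG$ is semisimple and has the same semisimple Frobenius classes as $\sigma$ at a set of places of density one, then $\sigma'$ is $\hG$-conjugate to $\sigma$.
\end{lem}

\begin{proof}
By (i) and \cite{LafL}, the local system $\hg$ is \'etale and pure of weight $0$. By \cite[1.8.4]{Del80}, the absolute values in (ii) are given by the neutral element $h$ of an $\mathfrak{sl}_2$-triple through the monodromy operator $N\in\mathrm{Lie}(\hH)$. Take $h$ dominant for $\hH$. Its values on the simple roots lie in $[0,2]$, so its Killing norm in $\hg$ is maximal only when $N$ is regular. Thus $R$ contains a regular unipotent element of $\hH$. By (iii), it contains $\hH_\der$ and a generic $t\in\hT$.

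The Zariski closure of the image of $(\sigma,\sigma')$ is reductive. By Chebotarev's theorem, the two components of each of its elements have conjugate semisimple parts. The kernels of the two projections are therefore unipotent, hence trivial. So $\sigma'=\iota\circ\sigma$ for an embedding $\iota\colon R\to{}^LG$ that preserves semisimple classes.

Conjugate so that $\iota(t)=t$. Let $b\in R\cap\hT$. Then $\iota(b)\in\hT$, and $\iota(b)t^i=w_i(bt^i)$ for some $w_i\in W$. Two of the $w_i$ coincide. They fix a non-trivial power of $t$, so they are trivial, and $\iota(b)=b$. Next, $\iota$ preserves each root subgroup of $\hH$, as these are distinguished by $t$. After conjugating by $\hT$, it is the identity on $R\cap\hH$. Hence $\iota(r)=c(r)r$ for a cocycle $c$ of $\Lambda$ with values in $Z(\hH)$.

It remains to show that $c$ is a coboundary. Write $s=\exp(2\pi ix)$ with $x$ in the closed fundamental alcove. The simple roots of $\hH$ are the affine simple roots vanishing at $x$. Let $J$ be the set of the remaining affine simple roots, and $I$ the set of simple factors of $\hG$. The group $\Lambda$ acts through automorphisms of the alcove fixing $x$, and we have an equivariant exact sequence
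\[
1\to Z(\hH)\to(\C^\times)^J\to(\C^\times)^I\to1.
\]
The last map is given by the marks. It is surjective on invariants, because the marks are positive and $J$ meets every factor. By Shapiro's lemma, it suffices to show that $\alpha(c(\tau))=1$ whenever $\tau\in\Lambda$ fixes $\alpha\in J$.

Choose $r\in R$ above $\tau$ normalizing $\hT$ and the positive roots of $\hH$. The representations $\Ad$ and $\Ad\circ\iota$ of $R$ on $\hg$ are isomorphic. An isomorphism commutes with $t$, so it preserves the line $\hg_\alpha$. Hence $r$ and $c(\tau)r$ act on this line by the same scalar.
\end{proof}

\subsection{Globalization}
The next lemma is a variant of an argument of Beuzart-Plessis in the appendix to \cite{GHS}.

\begin{lem}\label{glob}
Let $G$ be quasi-split over $K$ with $G_\der$ simply connected. Let $\pi_i$ be supercuspidal representations with finite parameters at a non-empty finite set of places $v_i$. Let $y$ be another place, at which $G$ splits. There is a cuspidal representation $\Pi$ such that $\Pi_{v_i}$ and $\Pi_y$ are unramified twists of $\pi_i$ and of the Steinberg representation. Moreover, modulo the center of $\hG$, its parameter satisfies the hypotheses of Lemma \ref{twin} for $H=G$.
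\end{lem}

\begin{proof}
Choose a split place $w$ and a character $\xi$ of its Iwahori subgroup whose inertial parameter sends a tame generator to a generic element. Form the Poincar\'e series $P$ of the following function, modulo a central lattice at another place. At $v_i$ take a matrix coefficient, restricted to the subgroup generated by the compact subgroups. At $w$ take the idempotent of $\xi$, and at $y$ the Iwahori idempotent. Elsewhere take the idempotent of a compact open subgroup, which we shrink at one auxiliary place. The series $P$ is cuspidal, and its spectral components satisfy (i) and (iii).

Let $z$ be in the center of the Iwahori--Hecke algebra at $y$. Once the level is small enough, only the identity of $G(K)$ contributes to $\langle zP,P\rangle$. So the normalized spectral measures of $P$ at $y$ converge weakly to the Plancherel measure. By purity, as in the last proof, they are supported on the compact set of Satake parameters whose absolute values come from an $\mathfrak{sl}_2$-triple. The subset where the triple is principal is open and closed in it. This subset has positive Plancherel measure, because of the Steinberg representation. Hence some component $\Pi$ has principal monodromy at $y$.

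Up to twist, $\Pi_y$ is then a unitary subquotient of the functions on the flag variety. By \cite{Cas} it is trivial or Steinberg on each simple factor. Strong approximation and cuspidality exclude the trivial representation.
\end{proof}

\subsection{The trivial parameter}
The induction will start from the following result. Its proof uses one auxiliary prime, in the style of Taylor and Wiles.

\begin{prop}\label{triv}
If $G$ is split over $F$ and is not a torus, then no supercuspidal representation of $G(F)$ has trivial parameter.
\end{prop}

\begin{proof}
We may assume that $G$ is simple and simply connected. Suppose $\pi$ has trivial parameter. Let $K$ be the rational function field with a place $v$ such that $K_v=F$. Choose $\Pi$ as in Lemma \ref{glob} with $\Pi_v=\pi$. Its parameters $\sigma_\lambda$ form a compatible system with Zariski dense image. By \cite[9.8]{Del73}, all of them have trivial semisimplification at $v$. By purity they are unramified at $v$, with unipotent Frobenius. Let $S$ be the non-empty set of the other places where $\Pi$ ramifies, and let $X$ be its complement.

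By Larsen's theorem, as in \cite[\S6]{BHKT}, there are arbitrarily large primes $\ell$ for which $\sigma=\sigma_\lambda$ takes values in $\hG(\Z_\ell)$ and the geometric image of $\bar\sigma$ contains the image of $\hG_{\mathrm{sc}}(\mathbb F_\ell)$. From now on $\hg$ denotes the Lie algebra modulo $\ell$. It has no geometric invariants, so $H^1(X_{\overline{\mathbb F}_q},\Ad\sigma)$ is torsion-free with reduction $H^1(X_{\overline{\mathbb F}_q},\hg)$. The determinant of $1-\Fr$ on it is an algebraic number independent of $\lambda$. It is non-zero, since the weights are positive. Thus $H^1(X,\hg)=0$ for large $\ell$.

Put $u=\bar\sigma(\Fr_v)$, and let $\tau_v$ generate tame inertia at $v$. By Poitou--Tate duality, for each $Y\in\hg^u$ there is a class $c_Y\in H^1(X-v,\hg(1))$ that is trivial at $S$ and has $c_Y(\tau_v)=Y$. Fix a primitive cocharacter $\mu$ of $\hT$. Choose $g$ in the geometric fundamental group with $\bar\sigma(g)$ regular. If $u\neq1$, we require that $\log u$ is not orthogonal, for the Killing form, to any Weyl translate of $d\mu$ in the centralizer of $\bar\sigma(g)$. This is possible for large $\ell$, since we need only conjugate by a point outside a hypersurface of bounded degree.

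Consider the finite Galois group cut out by $\bar\sigma$, $\mu_\ell$ and the $c_Y$. Replacing $g$ by a power, we may assume that its order in this group is prime to $\ell$. Choose a place $w$ with Frobenius $\tau_vg$. Then $q_w\equiv1\pmod\ell$, and $c_Y(\Fr_w)\equiv Y$ modulo $(g-1)\hg$.

Let $\xi$ be the character of order $\ell$ of the Iwahori subgroup at $w$ attached to $\mu$. Let $M$ be the module of $\ell$-adically integral cusp forms that are $\pi$-isotypic at $v$, with level $\ker\xi$ at $w$ and a fixed level elsewhere. For large $\ell$, the idempotent of $\pi$ is integral and the finite subgroups of $G(K)$ have order prime to $\ell$. So $M$ is projective over the group ring of $\Z/\ell$. Its localization at the maximal ideal of the excursion algebra defined by $\bar\sigma$ is non-zero, and therefore has a non-zero $\xi$-eigenspace. We obtain a lift $\sigma'$ of $\bar\sigma$ \cite[\S\S4, 8]{BHKT}. It too is unramified at $v$ with unipotent Frobenius. At $w$ it takes values in a torus, because $\bar\sigma(\Fr_w)$ is regular \cite[\S5]{BHKT}. It sends $\tau_w$ to $\mu'(\zeta_\ell)$, with $\mu'$ a Weyl translate of $\mu$.

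Let $k$ be maximal such that $\sigma'$ is conjugate to $\sigma$ modulo $\varpi^k$, where $\varpi$ is a uniformizer of the coefficients. The difference is a non-zero class $b$ in the cohomology of $X-w$. It is ramified at $w$, since $H^1(X,\hg)=0$. So $\varpi^k$ has the valuation of $\zeta_\ell-1$, and $x=b(\tau_w)$ is a non-zero multiple of $d\mu'$. The reciprocity law for $b\cup c_Y$ involves only $v$ and $w$. It gives a non-zero constant $\kappa$ with
\[
\langle b(\Fr_v),Y\rangle=\kappa\langle x,Y\rangle\qquad\text{for all }Y\in\hg^u.
\]

If $u=1$, then $\sigma(\Fr_v)\equiv1$ modulo $\ell$, hence modulo $\varpi^{k+1}$. As $\sigma'(\Fr_v)$ is unipotent, $b(\Fr_v)$ is nilpotent. But it equals the non-zero semisimple element $\kappa x$. If $u\neq1$, compare the traces of the powers of $\Fr_v$ on the two Lie algebras. We find $\tr(\mathrm{ad}\,b(\Fr_v)\Ad u^j)=0$ for $0<j<\ell$, and so $\langle b(\Fr_v),\log u\rangle=0$. This contradicts the choice of $g$.
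\end{proof}

\section{Comparison of trace formulas}

We consider data $(G,H,F'/F)$ as in \S3, of one of three types: (a) $n=1$; (b) $n>1$ and $H=G$; (c) $n>1$ and $G$ semisimple. In type (c), functions and representations ``on $H$'' are on $H_1$, with the central character of \S3.2.

\subsection{The geometric side}
Let $E/F$ split $G^*$, $H$ and $\eta$, with Galois group $\Lambda$. By Krasner's lemma and the Grunwald--Wang theorem, we can choose a global field $K$, a $\Lambda$-extension $\mathbf E/K$, a cyclic extension $K'/K$ of degree $n$, and three places $v,u,y$ as follows. At each of them $\mathbf E/K$ completes to $E/F$. At $v$ the extension $K'/K$ completes to $F'/F$, and $u,y$ split in $K'$. Replace $K$ by a quadratic extension in which all three split. Each of them then has a twin $v^*,u^*,y^*$ with the same decomposition group in $\Gal(\mathbf EK'/K)$.

The groups $G^*$, $H$ and the map $\eta$ are now defined over $K$. We globalize $G$ with the given invariant at $v$, the opposite one at $v^*$, and no others. We place the lattice $\Xi$ at $v$. At a place split in $K'$, a function $f$ on $G(K_x)$ stands for $f\otimes e_U\otimes\dots\otimes e_U$, with $U$ small.

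If $f$ has elliptic support at some place, the integral
\[
J(f)=\int_{G(K')\Xi\backslash G(\A_{K'})}\sum_{\delta\in G(K')}f(g^{-1}\delta\theta(g))\,dg
\]
is a finite sum of elliptic orbital integrals. We have
\begin{equation}\label{prestab}
J(f)=c_G\sum_\gamma\sum_{\kappa\in\mathfrak K(T)}O^\kappa_\gamma(f),
\end{equation}
where $\gamma$ runs over the elliptic stable classes of $G^*(K)$ and $T$ is its centralizer. In $O^\kappa_\gamma$, the adelic classes above $\gamma$ are weighted by the pairing of $\kappa$ with their obstruction to being rational.

For $n=1$ this is Langlands's formula \cite{Lan83}, \cite[\S9]{Kot86a}, which also applies to $H$. For regular elements it uses only the Hasse principle, duality for tori and Ono's formula \cite{Oes}. Indeed $\ker^1(K,G)=1$, because $v$ has full decomposition group, and Ono's formula shows that
\[
\vol(T(K)\Xi\backslash T(\A))\,|\ker^1(K,T)|\,/\,|\mathfrak K(T)|
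\]
does not depend on $T$. For $n>1$, an adelic cochain $a$ with $\partial a=\gamma^\varepsilon$ is a cocycle modulo $T(K^s)$. Its class in $H^1(\A/K,T)=\mathfrak K(T)^*$ is the obstruction. If this class vanishes, then $a$ comes from $|\ker^1(K,T)|$ rational classes, and \eqref{prestab} follows in the same way.

Up to a constant, the product of the local transfer factors is the pairing of $\kappa$ with the obstruction. For $n=1$ see \cite[\S6.4]{LS} and \cite{Dil2}. For $n>1$ it follows from that case and the reciprocity law for the Brauer group.

\begin{lem}\label{approx}
Let $G$-regular elements $\gamma_x\in H(K_x)$ be given at $v,u,y$ and at finitely many places split in $\mathbf EK'$. Suppose that the first three are elliptic and that $\gamma_v$ is a norm. Then they can be approximated arbitrarily well by some $\gamma_H\in H(K)$ that is the norm of an element of $\widetilde G$ at every place.
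\end{lem}

\begin{proof}
Prescribe also $\gamma_x^{-1}$ at the twin $x^*$, and $G$-regular $[\mathbf EK':K]$-th powers at the remaining ramified places. Let $U\subset H(\A)$ be the open subgroup that is small at the prescribed places, is everything at the other places split in $\mathbf EK'$, and is hyperspecial elsewhere. By strong approximation, $H(K)U$ contains the image of $H_{\mathrm{sc}}(\A)$. So it is a normal subgroup, and the characters of the quotient come from $H^1(W_K,Z(\hH))$. Being trivial at almost all split places, they come from $H^1(\mathbf EK'/K,Z(\hH))$. Such a class kills the prescribed adele, since twins cancel. This gives $\gamma_H$. At the unprescribed places that do not split completely, $\gamma_H$ is bounded and $K'$ is unramified, so $\gamma_H$ is a norm.
\end{proof}

Let $\mathcal V$ be $\{v\}$ or $\{v,y,w\}$, where $w$ splits in $\mathbf EK'$. For $x\in\mathcal V$, fix matching functions $f_x,f_x^H$ with $G$-regular support, and a $G$-regular element $\gamma_x\in H(K_x)$. At $v$ and $y$ we assume that the supports and $\gamma_x$ are elliptic, and that $\gamma_v$ is a norm. Let $b$ and $b^H$ be products of elements of the Bernstein centers at the places of $\mathcal V-\{w\}$. In type (a), assume that $f_x^H$ and $b^H$ are $\Out(H)$-invariant at these places. For a finite set $S$ of places, let $\mathbb T$ be the spherical Hecke algebra of $G$ at the places of $K'$ of degree one over $K$ outside $S$. It maps to the Hecke algebra of $H$ by $h\mapsto h^H$.

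\begin{lem}\label{test}
One can choose $S$ and complete these functions to $f$ and $f^H$ so that, for non-zero constants $c$ and $c'$:
\begin{enumerate}
\item $J(hf)=cJ^H(h^Hf^H)$ for all $h\in\mathbb T$;
\item $J(bf)=c'\prod_{x\in\mathcal V}O^H_{\gamma_x}(bf_x)$;
\item in types (a) and (b), $cJ^H(b^Hf^H)=c'\prod_{x\in\mathcal V}SO_{\gamma_x}(b^Hf_x^H)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\gamma_H$ by Lemma \ref{approx}, elliptic at $u$, and let $(\gamma,\kappa)$ be its image. Let $S$ contain all bad places, so that $\gamma_H$ is integral and regular modulo each place outside $S$. Take unit functions outside $S$. At $x\in S-\mathcal V$, take $f_x$ supported near the classes above $\gamma$, with orbital integrals transforming by $\kappa^{-1}$ on each stable class and $O^H_{\gamma_H}(f_x)\neq0$. Take $f_u^H$ stabilizing, so that only $\kappa=1$ occurs in \eqref{prestab} for $H$.

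Suppose $(\gamma',\kappa')$ contributes to $J(hf)$, and let $H'$ be its datum. The groups $G_{\mathrm{ad}}(K_x)$ act on $O^{\kappa'}_{\gamma'}$ through a class $\omega'\in H^1(K,Z(\hG_{\mathrm{sc}}))$. The group $H'$ splits over $\mathbf E$ if and only if $\omega'|_{\mathbf E}=1$. Let $\omega$ be the class of $\kappa$. Then $\omega'/\omega$ is unramified outside $S$, is trivial on $S-\mathcal V$, and has conductor at $\mathcal V$ bounded in terms of the $f_x$. So $\omega'|_{\mathbf E}$ lies in a finite set that does not grow with $S$. Enlarging $S$ forces it to be trivial. Then $H'$ is determined by its localization at $u$, which is $H$. Now (1) follows from \eqref{prestab}, the product formula and the fundamental lemmas.

Only finitely many rational stable classes meet the supports of $bf$ and $b^Hf^H$. Shrinking the support at $u$ leaves only $(\gamma,\kappa)$ for $G$, and the $\Out(H)$-orbit of $\gamma_H$ for $H$. The members of this orbit contribute equally, by invariance and the product formula. This proves (2) and (3).
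\end{proof}

\subsection{The spectral side}
Let $\mathbb B=\mathbb T\otimes\bigotimes_{x\in\mathcal V}\mathfrak Z(G(K'_x))$, where $K'_x$ is the completion at a chosen place above $x$.

\begin{lem}\label{spec}
The functional $b\mapsto J(bf)$ on $\mathbb B$ is a finite sum of functionals $J_\fn$, each killed by a power of a maximal ideal $\fn$. Each $\fn$ that occurs is attached to a global parameter $\sigma$, whose Frobenius classes and local parameters at $\mathcal V$ are those given by $\fn$. At $x\in\mathcal V$, the ideal $\fn$ lies in the Zariski closure of the set of infinitesimal characters at which $f_x$ has a non-zero trace.
\end{lem}

\begin{proof}
The number $J(bf)$ is an integral of the kernel of $bf$. So it depends only on the action of $b$ on the compactly supported automorphic functions of the given level. Pseudo-Eisenstein series are dense in that space \cite[II.1]{MW}. Hence it depends only on the image $B$ of $\mathbb B$ in the ring of regular functions on a finite union of tori of cuspidal data. This ring is finite over the Bernstein center at $v$. Therefore $B$ is too, and each maximal ideal of $B$ comes from a cuspidal datum, which has a parameter.

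If $z$ is central at $x$ and $zf_x$ has vanishing traces, then $zf_x$ has vanishing orbital integrals, so $z$ kills our functional. This gives the last assertion. Applied to the finite spectrum of $f_v$, it shows that the functional factors through a finite-dimensional quotient of $B$.
\end{proof}

Write $J_\fn(f)$ for the value of $J_\fn$ at $1$. For a maximal ideal $\fm$ of $\mathbb T$, let $J_\fm(f)$ be the sum of the $J_\fn(f)$ with $\fn$ above $\fm$. The same applies to $H$, with $\mathbb T$ acting by $h\mapsto h^H$. Lemma \ref{test}(1) gives
\begin{equation}\label{eig}
J_\fm(f)=cJ^H_\fm(f^H).
\end{equation}
Suppose $z$ is central at $x$ and takes finitely many values on the representations where $f_x$ has non-zero trace. Then $J_\fn(zf)=z(\fn)J_\fn(f)$. If $z$ is also cyclic, then by Chebotarev's theorem $z(\fn)$ depends only on $\fm$, and is the same for $G$ and $H$. We denote it by $z(\fm)$.

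\subsection{Local consequences}
In type (b), a cyclic $z$ for $G(F')$ gives $z^H\in\mathfrak Z(G(F))$ by restriction of parameters to $W_{F'}$.

\begin{prop}\label{commute}
In types (a) and (b), let $f$ and $f^H$ be matching functions with $G$-regular elliptic support, with $f^H$ invariant. If $z$ is cyclic, then $zf$ and $z^Hf^H$ match on the elliptic set.
\end{prop}

\begin{proof}
Take $\mathcal V=\{v\}$. Multiply \eqref{eig} by $z(\fm)$, sum over $\fm$, and use Lemma \ref{test}(2),(3). This gives the identity at all norms. In type (b) it remains to see that the stable integrals of $z^Hf^H$ vanish at the other elliptic elements. This holds for $f^H$. It persists because $z^H$ commutes with twisting by the characters of $D(F)$ that are trivial on norms.
\end{proof}

To determine parameters exactly, we impose the hypotheses of Lemma \ref{twin} at $y$ and $w$, as follows.

At $y$, let $f_y^H$ be the average under $\Out(H)$ of a non-negative function with $G$-regular elliptic support close to $1$. Its trace on the Steinberg representation is non-zero. Let $f_y$ be an $H$-pure match. Let $z_y$ be a polynomial in the traces on $\mathrm{Lie}(\hG_{\mathrm{ad}})$ that equals $1$ at the Steinberg parameter of $H$. We require it to vanish at all parameters with different such traces that occur for $f_y$ or $f_y^H$. By Corollary \ref{ell}(1), $z_y^Hf_y^H$ has a non-zero stable elliptic integral.

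At $w$, choose a character $\xi$ of the Iwahori subgroup $I$ attached to a generic element. Let $f_w=e_\xi\lambda e_\xi$, with $\lambda$ a strictly dominant translation. It is supported on $I\lambda I$, which consists of split regular elements. On the split torus the transfer factor is a ratio of discriminants, up to a constant. So we may take for $f_w^H$ a combination of the analogous functions for the $W$-translates of $(\lambda,\xi)$.

With these choices, consider a parameter of $H$ that contributes to Lemma \ref{spec}, is finite at $v$, and has $z_y^H\neq0$. Its image in $\hG_{\mathrm{ad}}\rtimes\Lambda$ satisfies the hypotheses of Lemma \ref{twin}.

Write $\varphi\approx\varphi'$ if two parameters have the same traces in all representations of ${}^LG$ and become conjugate in $\hG_{\mathrm{ad}}\rtimes\Lambda$. Then $\varphi'$ is a central twist of $\varphi$. For semisimple simply connected $G$ this relation is equality.

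\begin{prop}\label{exact}
In type (a), let $\psi$ be a finite parameter of $H$. Let $\Theta$ be a combination of characters of $\Pi_\psi(H)$ that is stable on the elliptic set. If $f_v$ has $G$-regular elliptic support and $\Theta(f_v^H)\neq0$, then $f_v$ has non-zero trace on some $\pi$ with $\varphi_\pi\approx\eta\psi$.
\end{prop}

\begin{proof}
Choose an invariant $e\in\mathfrak Z(H)$ which, on the spectrum of $f_v^H$, is the characteristic function of the parameters $\psi'$ with $\eta\psi'\approx\eta\psi$. Then $ef_v^H$ has a non-zero stable elliptic integral. By Lemma \ref{test}(3) we can arrange that $J^H_\fm(ez_y^Hf^H)\neq0$ for some $\fm$. So some parameter $\sigma_H$ above $\fm$ has $e=1$ and $z_y^H\neq0$, and Lemma \ref{twin} applies to it. Therefore all parameters above $\fm$, for $H$ or for $G$, are conjugate to $\eta\sigma_H$ modulo the center. In particular $e=1$ on all of those that contribute for $H$, and $J_\fm^H(f^H)\neq0$. By \eqref{eig}, some parameter of $G$ above $\fm$ contributes. Its restriction at $v$ lies in the spectrum of $f_v$ and is $\approx\eta\psi$.
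\end{proof}

\begin{prop}\label{descent}
Let $G$ be quasi-split, semisimple and simply connected. Let $\varphi'\in\Psi'=\Psi_G(L'/F')$ be elliptic, and assume that $\Pi(\Psi')$ is finite. If $\Pi_{\varphi'}$ has a $\theta$-stable member $\pi$, then there are an elliptic datum $(H,s,\eta)$ over $F$ and an irreducible representation of $H_1(F)$ whose parameter $\psi$ satisfies $\eta\circ\psi|_{W_{F'}}=\varphi'$.
\end{prop}

\begin{proof}
The parameters with the same traces as $\varphi'$ are elliptic and lie in $\Psi'$. By Corollary \ref{ell}(3), there is an $f_v$ with elliptic support whose twisted trace is non-zero on $\pi$ and zero on all other representations with such parameters. Choose a cyclic $z_v$ equal to $1$ at $\varphi'$ and vanishing on the rest of the spectrum of $f_v$. Then $z_vf_v$ has the traces of a matrix coefficient of $\pi$. Hence $O^H_{\gamma_v}(z_vf_v)\neq0$ for some $H$ and some elliptic $\gamma_v$.

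By Proposition \ref{commute}, the function $z_yf_y$ also has a non-zero integral $O^H$. Lemma \ref{test}(2) gives an $\fm$ with $J_\fm(f)\neq0$ and $z_v(\fm)z_y(\fm)\neq0$. A parameter $\sigma$ of $G$ contributing above $\fm$ restricts to $\varphi'$ at $v$. By \eqref{eig} there is also a parameter $\sigma_1$ of $H_1$ above $\fm$. Lemma \ref{twin}, over $K'$, shows that $\sigma$ is conjugate to $\eta\circ\sigma_1|_{W_{K'}}$. Restrict to $v$.
\end{proof}

\begin{prop}\label{positive}
Let $G$ be quasi-split with $G_\der$ simply connected. Let $\varphi$ be finite and elliptic, with $\Pi_\varphi$ finite. Every $\pi\in\Pi_\varphi$ occurs in a non-negative combination of characters of $\Pi_\varphi$ that is stable on the elliptic set.
\end{prop}

\begin{proof}
Choose $\Pi$ by Lemma \ref{glob}, with twists of $\pi$ at $v$ and $v^*$. In this proof $y$ denotes the split place of that lemma, and the central lattice is at an auxiliary place. Let $\sigma$ be the parameter of $\Pi$.

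Let $f_v$ have elliptic support and vanishing stable integrals. Let $f_y$ be the alternating sum of the idempotents of the standard parahoric subgroups. Its orbital integrals vanish on non-elliptic regular classes and are constant on elliptic stable classes \cite{Kot88}. In \eqref{prestab}, the term $\kappa=1$ vanishes at $v$ and the others vanish at $y$. So $J(f)=0$ for every choice of the remaining components of $f$.

As $\sigma$ is elliptic, a Hecke operator separates $\Pi$ from the non-cuspidal spectrum of any given level. By linear independence of characters away from $v$ and $y$, we obtain
\[
\sum_{\Pi_1}m(\Pi_1)\,\tr\Pi_{1,y}(f_y)\,\tr\Pi_{1,v}(f_v)=0.
\]
Here $\Pi_1$ runs over the cuspidal representations that agree with $\Pi$ away from $v$ and $y$.

By Lemma \ref{twin}, the parameter of $\Pi_1$ is $c\sigma$ for a cocycle $c$ with values in $Z(\hG)$. For $\tau\in W_{\mathbf E}$, density shows that $c(\tau)g$ is conjugate to $g$ for all semisimple $g\in\hG_\der\sigma(\tau)$. This forces $c(\tau)=1$, so $c$ is a cocycle of $\Lambda$. At $v^*$ we get $c\varphi=\varphi$. Hence $\Pi_{1,v}$ and $\Pi_v$ have the same parameter. At $y$ the cocycle is trivial, so $\Pi_{1,y}$ is a twist of the Steinberg representation, as in Lemma \ref{glob}. The numbers $\tr\Pi_{1,y}(f_y)$ are therefore non-zero and equal. Removing the unramified twist at $v$ gives the required combination.
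\end{proof}

\section{The induction}

\begin{Def}
For a finite parameter $\varphi$ of a quasi-split group, $\mathrm C(\varphi)$ is the following statement. The set $\Pi_\varphi$ is finite. If $\varphi$ is elliptic, some non-zero non-negative combination $\Theta_\varphi$ of its characters is stable on the elliptic set; otherwise we put $\Theta_\varphi=0$. The stable projection of the character of each member of $\Pi_\varphi$ is a multiple of $\Theta_\varphi$.
\end{Def}

\begin{thm}\label{main}
The statement $\mathrm C(\varphi)$ holds for all finite parameters of all quasi-split groups over local function fields.
\end{thm}

We argue by induction on $\dim G_\der$, over all fields at once. Tori are clear. So we assume the theorem for all groups with smaller derived group. These include the proper Levi subgroups and proper endoscopic groups of $G$. Passing to a $z$-extension changes neither $\Pi_\varphi$ nor $\bar S_\varphi$, so we assume that $G_\der$ is simply connected.

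\subsection{The endoscopic part of a packet}
Let $\Psi=\Psi_G(L/F)$, and let $e(\Psi)$ be the number of its elliptic members. Let $R(\Psi)$ be the complex vector space with basis $\Pi(\Psi)$. Let $E(\Psi)$ be the space of restrictions of the characters to the elliptic set, and let $S(\Psi)$ be its stable projection. In the next two results $G$ may be any inner form.

\begin{prop}\label{decomp}
Let $(H,s,\eta)$ be elliptic, and assume $\mathrm C(\psi)$ whenever $\eta\psi\in\Psi$.
\begin{enumerate}
\item The $H$-component of an element of $E(\Psi)$ is a combination of the $\Theta_\psi$ with $\eta\psi\in\Psi$.
\item If $E(\Psi)$ has finite dimension and $\eta\psi\in\Psi$, then $\Tr(\Theta_\psi)$ is a combination of characters with parameter $\approx\eta\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f^H$ be invariant and stabilizing, with $G$-regular elliptic support. Suppose it is killed by all these $\Theta_\psi$. By $\mathrm C(\psi)$, it has trace zero on every representation whose parameter maps into $\Psi$. Let $f$ be an $H$-pure match. Choose a cyclic $z$ that equals $1$ on $\Psi$ and such that $z^H$ vanishes on the spectrum of $f^H$. Then $z^Hf^H$ has vanishing orbital integrals. By Proposition \ref{commute}, applied to every datum, so does $zf$. For $\Theta\in E(\Psi)$ we get $\Theta(f)=\Theta(zf)=0$, by Corollary \ref{ell}(1). This proves (1). Part (2) is dual to Proposition \ref{exact}.
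\end{proof}

The pairs $(H,\psi)$ with $\psi$ elliptic and $\eta\psi\in\Psi$ are finite in number up to isomorphism. If $\varphi$ is elliptic, those with $\eta\psi=\varphi$ correspond to the conjugacy classes of $\bar S_\varphi$. Call the class of $s$ \emph{$\zeta$-regular} if $\zeta([\dot x,\dot s])=1$ for all $x$ centralizing $s$ in $\bar S_\varphi$.

\begin{cor}\label{count}
Assume $\mathrm C(\psi)$ for all elliptic data, including $G^*$, and all $\psi$ with $\eta\psi\in\Psi$. If $\varphi\in\Psi$ is elliptic, then $|\Pi_\varphi(G)|$ is the number of $\zeta$-regular classes of $\bar S_\varphi$.
\end{cor}

\begin{proof}
The stabilizer of $\psi$ in $\Out(H)$ is the image of the centralizer of $s$ in $\bar S_\varphi$. By \eqref{out} and the positivity of $\Theta_\psi$, it acts on $\Theta_\psi$ through $\zeta([\dot x,\dot s])^{\pm1}$; compare \cite{Art06}. So $\Tr(\Theta_\psi)\neq0$ exactly when the class is $\zeta$-regular. The non-zero transfers of inequivalent pairs are independent, and by Proposition \ref{decomp} they span $E(\Psi)$. By part (2) of that proposition and Corollary \ref{ell}(3), those with $\eta\psi\approx\varphi$ form a basis of the span of the packets of the $\varphi'\approx\varphi$. Both numbers in the statement are unchanged by a central twist of $\varphi$, so they are equal.
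\end{proof}

From now on $G$ is quasi-split. Let $\mathcal P(\Psi)$ be the set of pairs consisting of $\varphi\in\Psi$ and a conjugacy class of $\pi_0(\bar S_\varphi)$, up to conjugation. Let $\mathcal P^0(\Psi)$ be the complement of the pairs $(\varphi,1)$ with $\varphi$ elliptic.

\begin{lem}\label{lines}
Suppose that $S(\Psi)$ has finite dimension, or that $\Pi(\Psi)$ is finite. Then both hold, and $S(\Psi)\subset E(\Psi)$. The space $R(\Psi)$ has a filtration whose graded space is the direct sum of $S(\Psi)$ and of lines indexed by $\mathcal P^0(\Psi)$. Central twists and field automorphisms that preserve the situation permute these lines as they permute the indices.
\end{lem}

\begin{proof}
By Proposition \ref{decomp}, $E(\Psi)$ has finite dimension and is the direct sum of $S(\Psi)$ and the lines $\C\Tr(\Theta_\psi)$ with $H\neq G$. For a proper Levi subgroup $M$, the space $E(\Psi_M)$ is a sum of such lines, now including $H=M$. Filter $R(\Psi)$ by the size of the Levi subgroup from which a representation is induced. By Corollary \ref{ell}(2) and van Dijk's formula, the graded piece for $M$ is the space of coinvariants of $E(\Psi_M)$ under the relative Weyl group $W(M)$.

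This group acts on $M$ by automorphisms preserving a pinning. They preserve $\Delta_0$ up to characters of $H(F)$. By the positivity of $\Theta_\psi$, the stabilizer of a line acts trivially on it. We thus get one line for each conjugacy class of triples $(M,H,\psi)$, other than those with $M=H=G$. Here $H$ is an elliptic datum for $M$ and $\psi$ is an elliptic parameter of $H$.

A triple gives $\varphi=\eta\psi$ and the coset $sA\subset\bar S_\varphi$, where $A=Z(\widehat M)^\Gamma/Z(\hG)^\Gamma$. Ellipticity says that $A$ is a maximal torus of the connected centralizer of $s$. Conversely, such a coset determines the triple. By Steinberg's theorem on semisimple automorphisms, every component of a complex reductive group contains such a coset, and it is unique up to conjugation by the identity component. So the triples correspond to $\mathcal P(\Psi)$. The construction is canonical, which gives the last assertion.
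\end{proof}

\begin{lem}\label{crit}
Suppose that $\dim S(\Psi)\leq e(\Psi)$, and that $\Pi_\varphi\neq\emptyset$ for every elliptic $\varphi\in\Psi$. Then $\mathrm C(\varphi)$ holds for all $\varphi\in\Psi$. If $G$ is semisimple, it suffices to assume non-emptiness when $S_\varphi=1$.
\end{lem}

\begin{proof}
The set $\Pi(\Psi)$ is finite by Lemma \ref{lines}. If $G$ is semisimple and $S_\varphi\neq1$, then $\Pi_\varphi\neq\emptyset$ by Proposition \ref{decomp}(2). Proposition \ref{positive} provides $e(\Psi)$ stable combinations $\Theta_\varphi$. They are orthogonal by Corollary \ref{ell}(3), so they form a basis of $S(\Psi)$. Stable projection is self-adjoint, and a member of $\Pi_\varphi$ is orthogonal to $\Theta_{\varphi'}$ for $\varphi'\neq\varphi$. This gives the last clause of $\mathrm C(\varphi)$.
\end{proof}

\subsection{Simply connected groups}
In this subsection $G$ is semisimple and simply connected, so $\hG$ is adjoint. We write $\mathrm C(L/F)$ for the statement that $\mathrm C(\varphi)$ holds on $\Psi_G(L/F)$.

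Fix $d$. There are finitely many groups $\hG\rtimes\Lambda$ with $|\Lambda|\leq d$, and each has finitely many classes of subgroups of order at most $d$. Choose a multiple $N$ of $d!$ such that every component of the normalizer of each of these subgroups contains an element of order dividing $N$.

\begin{prop}\label{upper}
Let $[L:F]\leq d$, and let $F'/F$ be cyclic of degree $n$ divisible by $N$. Assume $\mathrm C(LF'/F')$, and put $\Psi=\Psi_G(LF'/F)$. Then $\dim S(\Psi)\leq e(\Psi)$.
\end{prop}

\begin{proof}
Put $\Psi'=\Psi_G(LF'/F')$. Let $\mathcal T$ be the span of the twisted characters of the $\theta$-stable members of $\Pi(\Psi')$. By Lemma \ref{lines} and $\mathrm C(LF'/F')$, the graded space of $R(\Psi')$ is a sum of lines indexed by $\mathcal P(\Psi')$. Since $\theta$ has finite order,
\begin{equation}\label{up}
\dim\mathcal T\leq|\Pi(\Psi')^\theta|=\tr(\theta\mid R(\Psi'))\leq|\mathcal P(\Psi')^\theta|.
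\end{equation}

Next we bound $\dim\mathcal T$ from below. Let $M$ be a standard Levi subgroup over $F$, possibly $G$. An element $\Theta\in S(\Psi_M)$ defines a functional $f'\mapsto\Theta(f)$ on functions with elliptic support in $M(F')\theta$, where $f$ is a stabilizing match of $f'$. We claim that it comes from the analogous space $\mathcal T_M$.

Suppose $f'$ is killed by $\mathcal T_M$. Choose a cyclic $z$ over $F'$ that equals $1$ on $\Psi'_M$ and vanishes on the spectrum of $f'$. Then $zf'$ has vanishing orbital integrals. By Proposition \ref{commute} in type (b), the stable elliptic integrals of $zf$ vanish. By the same proposition in type (a), so do its other components. So $\tr\pi(f)=\tr\pi(zf)=0$ for $\pi\in\Pi(\Psi_M)$, and $\Theta(f)=0$. This proves the claim.

Now induce these elements of $\mathcal T_M$ to $\widetilde G$. By van Dijk's formula, the result vanishes at regular elements whose norm is not conjugate into $M$. At elements that are elliptic in $M$ it is, up to a non-zero factor, the sum of the $W(M)$-translates of $\Theta$ evaluated at the norm. For $M=G$ every elliptic element is a norm, so $G$ contributes $\dim S(\Psi)$ to $\dim\mathcal T$.

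For $M\neq G$, restricting to norms amounts to averaging over the finite group
\[
X_M=H^1(\Gal(F'/F),Z(\widehat M)^{W_{F'}}),
\]
which acts by twisting. Let $o_M$ be the number of orbits of $W(M)\ltimes X_M$ on the elliptic members of $\Psi_M$. The averages of the $\Theta_\varphi$ over different orbits are non-zero and independent, by positivity and Corollary \ref{ell}(3). Summing over the conjugacy classes of Levi subgroups, we obtain
\begin{equation}\label{low}
\dim\mathcal T\geq\dim S(\Psi)+\sum_{M\neq G}o_M.
\end{equation}

It remains to count $\mathcal P(\Psi')^\theta$. Lift $\theta$ to $\tau\in\Gal(LF'/F)$. Then $\tau^n=1$, because $d!$ divides $n$. For $\theta$-stable $\varphi'$, let $\widetilde S_{\varphi'}$ be the set of $g\in\hG\rtimes\Gal(L/F)$ above $\tau$ with $g\varphi'(w)g^{-1}=\varphi'(\tau w\tau^{-1})$. It is a coset of $S_{\varphi'}$. By Brauer's permutation lemma, $|\mathcal P(\Psi')^\theta|$ is the number of pairs consisting of such a $\varphi'$ and an $S_{\varphi'}$-conjugacy class of components of $\widetilde S_{\varphi'}$.

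By the choice of $N$, each component contains an element $g$ with $g^n=1$. Sending $\tau$ to $g$ extends $\varphi'$ to some $\varphi\in\Psi$, which comes from an elliptic parameter of some $M$. The pair depends only on the orbit of this parameter under $W(M)\ltimes X_M$. Indeed, $Z(\widehat M)$ is an induced torus, so $Z(\widehat M)^{W_{F'}}$ is a connected subgroup of $S_{\varphi'}$. Hence
\[
|\mathcal P(\Psi')^\theta|\leq e(\Psi)+\sum_{M\neq G}o_M.
\]
Combine this with \eqref{up} and \eqref{low}.
\end{proof}

\begin{prop}\label{exist}
Let $F\subset F_1\subset L$ with $F_1/F$ cyclic of prime degree $r$, and assume $\mathrm C(L/F_1)$. If $\varphi\in\Psi_G(L/F)$ has $S_\varphi=1$, then $\Pi_\varphi\neq\emptyset$.
\end{prop}

\begin{proof}
Let $\varphi'=\varphi|_{W_{F_1}}$ and $S'=S_{\varphi'}$, and let $\tau\in W_F$ lift the generator $\theta$. Conjugation by $\varphi(\tau)$ is an automorphism of $S'$ of order dividing $r$, with no non-trivial fixed point. A reductive group of positive dimension has no such automorphism, so $S'$ is finite. The map $x\mapsto x^{-1}\varphi(\tau)x\varphi(\tau)^{-1}$ is then a bijection of $S'$. It follows that the coset $S'\varphi(\tau)$ is a single $S'$-conjugacy class, and that $\varphi(\tau)$ fixes no non-trivial conjugacy class of $S'$.

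The number of classes of $S'$ is therefore $1$ modulo $r$. By Corollary \ref{count}, so is $|\Pi_{\varphi'}|$. Hence $\theta$ fixes a member of $\Pi_{\varphi'}$. Let $(H,s,\eta)$ and $\psi$ be given by Proposition \ref{descent}. Modulo the central $\C^\times$ of $\hH_1$, the element $\psi(\tau)$ lies in ${}^LH$. Its image under $\eta$ belongs to $S'\varphi(\tau)$ and commutes with $s\in S'$. So $\varphi(\tau)$ fixes the class of $s$. Thus $s=1$ and $H=G$. Now $\psi$ gives the parameter of a representation of $G(F)$. It extends $\varphi'$, and so it is conjugate to $\varphi$.
\end{proof}

\begin{lem}\label{step}
Let $[L:F]\leq d$. Let $F\subset F_0\subset F'$, with $F'/F$ cyclic, $L\cap F'\subset F_0$, and $[F':F_0]$ divisible by $N$. Then $\mathrm C(LF_0/F_0)$ and $\mathrm C(LF'/F')$ imply $\mathrm C(L/F)$.
\end{lem}

\begin{proof}
We prove $\mathrm C(LF'/F_1)$ for $F\subset F_1\subset F_0$, by descending induction on $F_1$. Proposition \ref{upper} gives the bound required in Lemma \ref{crit}. It remains to treat the parameters $\varphi$ with $S_\varphi=1$. If $F_1\neq F_0$, apply Proposition \ref{exist}. If $F_1=F_0$, then
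\[
\Gal(LF'/F_0)=\Gal(LF_0/F_0)\times\Gal(F'/F_0).
\]
The second factor is central and acts trivially on $\hG$, so $\varphi$ maps it into $S_\varphi=1$. Hence $\varphi\in\Psi_G(LF_0/F_0)$, and its packet is non-empty by hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for simply connected $G$]
We prove $\mathrm C(L/F)$ by induction on $d=[L:F]$, for all $F$ and all quasi-split forms. If $d=1$, then $G$ is split and $\Psi$ consists of the trivial parameter. By Proposition \ref{triv}, its packet consists of the constituents of the principal series normalized-induced from the trivial character. That representation is irreducible, and its character vanishes on the elliptic set. So $S(\Psi)=0$.

Let $d>1$. Since $\Gal(L/F)$ is solvable, $L$ contains a cyclic extension of $F$ of prime degree $r$. Suppose that this extension lies in a cyclic extension $F'/F$ of degree divisible by $dN$. Then Lemma \ref{step} applies with $F_0=L\cap F'$, and both of its hypotheses hold by induction.

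Such an $F'$ exists if the extension is unramified. It exists if $r=p$, by Artin--Schreier--Witt theory, after composing with an unramified extension of degree prime to $p$. In the remaining case the extension is obtained by adjoining an $r$-th root of a uniformizer. Then $F'$ exists provided that $F$ contains the roots of unity of order the prime-to-$p$ part of $dN$: take a Kummer extension and compose it with an unramified extension of $p$-power degree.

So $\mathrm C(L/F)$ holds for degree at most $d$ over every field containing these roots of unity. For general $F$, apply Lemma \ref{step} with $F_0$ and $F'$ unramified and sufficiently large.
\end{proof}

\subsection{Passage to general groups}
\begin{proof}[End of the proof of Theorem \ref{main}]
Let $G$ be quasi-split with $G_\der$ simply connected. The theorem is now known for $G_\der$. Put $\Psi=\Psi_G(L/F)$ and $\Lambda=\Gal(L/F)$. Two irreducible representations of $G(F)$ whose restrictions to $G_\der(F)$ share a constituent are twists of each other. Likewise, two parameters with the same adjoint image are twists of each other. Hence $\Pi(\Psi)$ is finite, and every elliptic parameter occurs. By Lemma \ref{crit}, we need only show that $\dim S(\Psi)\leq e(\Psi)$. We use induction on the order of the finite group $X=H^1(\Lambda,Z(\hG))$.

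Suppose $X=0$. Then no non-trivial twist of a member of $\Psi$ lies in $\Psi$. Induce from $G_\der(F)\Xi$ to $G(F)$ and take the part with parameters in $\Psi$. This operation is a left inverse of restriction on $R(\Psi)$, and it commutes with parabolic induction. By Corollary \ref{ell}(2), restriction to $G_\der(F)$ is therefore injective on $E(\Psi)$. It maps $S(\Psi)$ into the span of the stable characters attached to the images of the members of $\Psi$. This gives the bound.

Otherwise, choose $\chi\in X$ of prime order $r$, and view it as a character of $G(F)$. Let $I\subset\Z[\Lambda]$ be the augmentation ideal. We have $X=H^2(\Lambda,X^*(D))=\mathrm{Ext}^1_\Lambda(I,X^*(D))$. So $\chi$ defines a surjection of tori $D^\sharp\to D$ whose kernel $Q$ has character group $I$. Put $G^\sharp=G\times_DD^\sharp$. The group $H^1(\Lambda,I)$ is cyclic and maps onto $\langle\chi\rangle$, and $H^2(\Lambda,I)=0$. Hence the image of $G^\sharp(F)$ is $\ker\chi$, and $X$ is replaced by $X/\langle\chi\rangle$ for $G^\sharp$. Moreover $\Psi^\sharp=\Psi_{G^\sharp}(L/F)$ is the set of $\langle\chi\rangle$-orbits in $\Psi$. By induction, $\mathrm C$ holds on $\Psi^\sharp$.

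We first show that
\begin{equation}\label{chi}
|\Pi(\Psi)^\chi|=|\mathcal P(\Psi)^\chi|.
\end{equation}
By Clifford theory, the left side is the number of free orbits of $G(F)/\ker\chi$ on $\Pi(\Psi^\sharp)$. So $r-1$ times it is the codimension of the invariants in $R(\Psi^\sharp)$.

For $\varphi\in\Psi$ with image $\varphi^\sharp$, there is an exact sequence
\[
1\to\bar S_\varphi\to\bar S_{\varphi^\sharp}\xrightarrow{\ \omega\ }\langle\chi\rangle,
\]
in which the image of $\omega$ is the stabilizer of $\varphi$. Conjugation by $g\in G(F)$ moves a regular element within its stable class, by the image of $g$ in $H^1(F,Q)$. It therefore multiplies the transfer factor for $s$ by $\omega(s)(g)^{\pm1}$. By Lemma \ref{lines}, the codimension is the number of pairs $(\varphi^\sharp,[s])\in\mathcal P(\Psi^\sharp)$ with $\omega(s)\neq1$. By Brauer's permutation lemma, this number is $(r-1)|\mathcal P(\Psi)^\chi|$. This proves \eqref{chi}.

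Let $e_\chi$ be the number of elliptic members of $\Psi$ fixed by $\chi$, and let $0<j<r$. By Lemma \ref{lines}, the trace $|\Pi(\Psi)^\chi|$ of $\chi^j$ on $R(\Psi)$ is its trace on $S(\Psi)$ plus a sum of $|\mathcal P(\Psi)^\chi|-e_\chi$ roots of unity. So \eqref{chi} gives $\mathrm{Re}\,\tr(\chi^j\mid S(\Psi))\geq e_\chi$. The $\chi$-invariant elements of $S(\Psi)$ are supported on $\ker\chi$, so they embed in $S(\Psi^\sharp)$. That space has dimension $(e(\Psi)+(r-1)e_\chi)/r$. Therefore
\[
\dim S(\Psi)=r\dim S(\Psi)^\chi-\sum_{0<j<r}\tr(\chi^j\mid S(\Psi))\leq e(\Psi).\qedhere
\]
\end{proof}

\section{Applications to the Langlands conjectures}

\begin{proof}[Proof of Theorem \ref{B}]
After an unramified twist, $\varphi$ is finite. We have a central extension of finite groups
\[
1\to\pi_0(Z(\widehat{\overline G})^+)\to\pi_0(S_\varphi^+)\to\bar S_\varphi\to1.
\]
The number of its irreducible representations with central character $\zeta$ is the number of $\zeta$-regular classes of $\bar S_\varphi$. The commutators $[\dot x,\dot s]$ come from $Z(\hG_{\mathrm{sc}})^\Gamma$. By functoriality of the pairing of \cite[\S7.2]{Dil1}, the character $\zeta$ restricts on this group to Kottwitz's invariant of the inner twist. So the number depends only on $\bar S_\varphi$ and the inner twist, and it is unchanged by passing to a $z$-extension. We may thus assume that $G_\der$ is simply connected.

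Part (1) now follows from Theorem \ref{main} and Corollary \ref{count}. Part (2) follows from Theorem \ref{main}; all coefficients are positive by Proposition \ref{positive}. Part (3) follows from Proposition \ref{decomp}, since $\approx$ is equality in that case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Every connected reductive group is a rigid inner twist of its quasi-split form \cite{Dil1}. The class of $1$ is always $\zeta$-regular, so $\Pi_\varphi(G)\neq\emptyset$ for elliptic $\varphi$. Its members are supercuspidal, by compatibility with parabolic induction. If $G$ is quasi-split, any semisimple parameter comes from an elliptic parameter of a Levi subgroup $M$. It is then the parameter of every constituent of the representation induced from a member of that packet of $M(F)$.
\end{proof}

\begin{thebibliography}{BHKT}
\bibitem[Art96]{Art96} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
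\bibitem[Art06]{Art06} J. Arthur, \emph{A note on $L$-packets}, Pure Appl. Math. Q. 2 (2006).
\bibitem[BI]{BI} S. Bartling and K. Ito, \emph{Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.
\bibitem[BHT]{BHT} R. Beuzart-Plessis, M. Harris and J. Thorne, \emph{Inductive construction of Langlands global and local correspondences}, preprint (2025).
\bibitem[BHKT]{BHKT} G. B\"ockle, M. Harris, C. Khare and J. Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).
\bibitem[Cas]{Cas} W. Casselman, \emph{A new nonunitarity argument for $p$-adic representations}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\bibitem[CH]{CH} D. Ciubotaru and X. He, \emph{Cocenters of $p$-adic groups, III: Elliptic and rigid cocenters}, arXiv:1703.00378.
\bibitem[CF]{CF} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.
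\bibitem[Del73]{Del73} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349 (1973).
\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Dil1]{Dil1} P. Dillery, \emph{Rigid inner forms over local function fields}, Adv. Math. 430 (2023).
\bibitem[Dil2]{Dil2} P. Dillery, \emph{Rigid inner forms over global function fields}, arXiv:2110.10820.
\bibitem[EG]{EG} E. Ellers and N. Gordeev, \emph{Intersection of conjugacy classes with Bruhat cells in Chevalley groups}, Pacific J. Math. 214 (2004).
\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fu]{Fu} C. Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, arXiv:2501.00652.
\bibitem[GHS]{GHS} W. T. Gan, M. Harris and W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, arXiv:2109.07737.
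\bibitem[GL]{GL} A. Genestier and V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
\bibitem[Har]{Har} M. Harris, \emph{Local Langlands correspondences}, arXiv:2205.03848.
\bibitem[KV]{KV} D. Kazhdan and Y. Varshavsky, \emph{Endoscopic decomposition of elliptic Fargues--Scholze $L$-packets}, arXiv:2503.00621.
\bibitem[Kot86a]{Kot86a} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem[Kot86b]{Kot86b} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).
\bibitem[Kot88]{Kot88} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem[LafL]{LafL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LafV]{LafV} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
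\bibitem[Lan79]{Lan79} R. Langlands, \emph{Stable conjugacy: definitions and lemmas}, Canad. J. Math. 31 (1979).
\bibitem[Lan83]{Lan83} R. Langlands, \emph{Les d\'ebuts d'une formule des traces stable}, Publ. Math. Univ. Paris VII 13 (1983).
\bibitem[LS]{LS} R. Langlands and D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[LH]{LH} B. Lemaire and G. Henniart, \emph{Repr\'esentations des espaces tordus sur un groupe r\'eductif connexe $\mathfrak p$-adique}, Ast\'erisque 386 (2017).
\bibitem[Li]{Li} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.
\bibitem[MS]{MS} R. Meyer and M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
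\bibitem[Oes]{Oes} J. Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent. Math. 78 (1984).
\bibitem[SS]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem[Tha]{Tha} N. Q. Thang, \emph{On Galois cohomology and weak approximation of connected reductive groups over fields of positive characteristic}, Proc. Japan Acad. 87 (2011).
\end{thebibliography}

\end{document}
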